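\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\h}{\mathcal H}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathbf g}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{von Neumann equivalence and lattices in $\SL_n(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

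\begin{abstract}
We prove that a countable group von Neumann equivalent to a lattice in $\SL_n(\R)$, $n\geq3$, is measure equivalent to it. Modulo a finite normal subgroup, it is therefore a lattice in $\Aut(\PSL_n(\R))$. This extends Furman's rigidity theorem for these lattices from measure spaces to arbitrary semifinite von Neumann algebras.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ishan, Peterson and Ruth \cite{IPR19} defined von Neumann equivalence (vNE) as a common weakening of measure equivalence (ME) and W*-equivalence (W*E). Two countable groups are vNE if they have commuting trace preserving actions on a semifinite von Neumann algebra, each with a fundamental domain of finite trace. Amenability, the Haagerup property, property (T) and proper proximality are vNE invariants \cite{IPR19}. So are weak amenability and the approximation property \cite{Ish21}, and exactness \cite{Bat22}. Behind these results lies the question of how much of a group its vNE class remembers.

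Higher rank lattices are the classical test case. Furman \cite{Fur99} showed that a group which is ME to a lattice in a simple Lie group of rank at least two is virtually a lattice in the same Lie group. On the W* side, the recent preprints \cite{OAI26a,OAI26b} classify the finite index correspondences of the factors of property (T) lattices, and deduce Connes' rigidity conjecture for these groups. Neither theorem covers vNE. A von Neumann coupling carries an arbitrary finite von Neumann algebra of coefficients, whereas this algebra is commutative for ME and finite dimensional for finite index correspondences. Moreover, vNE is strictly weaker than ME: the free groups $F_2$ and $F_\infty$ are W*E by \cite{OAI26c}, but are not ME by \cite{Gab02}.

We determine the vNE class of $\SL_n(\mathbb Z)$ for every $n\geq3$.

\begin{thm}\label{main}
Let $n\geq3$, let $\Gamma$ be a lattice in $\SL_n(\R)$, and let $\Lambda$ be a countable group. The following are equivalent.
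\begin{enumerate}
\item $\Lambda$ is von Neumann equivalent to $\Gamma$.
\item $\Lambda$ is measure equivalent to $\Gamma$.
\item There is a homomorphism $\Lambda\to\Aut(\PSL_n(\R))$ with finite kernel whose image is a lattice.
\end{enumerate}
\end{thm}

The equivalence of (2) and (3) is Furman's theorem, and (2)$\Rightarrow$(1) is in \cite{IPR19}. We prove (1)$\Rightarrow$(2). Together with \cite[Example 5.2]{IPR19}, this gives a noncommutative form of orbit equivalence rigidity.

\begin{cor}
Let $\Gamma$ and $\Lambda$ as above act by trace preserving automorphisms on tracial von Neumann algebras $A$ and $B$. If a trace preserving isomorphism $A\rtimes\Gamma\cong B\rtimes\Lambda$ maps $A$ onto $B$, then $\Lambda$ satisfies \emph{(3)}.
\end{cor}

Most of the work goes into the following statement about self-couplings. Throughout,
\[
G=\SL_n(\R),\qquad H=\PGL_n(\R),\qquad \widehat H=\Aut(\PSL_n(\R))=H\rtimes\mathbb Z/2\mathbb Z,\qquad n\geq3.
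\]

\begin{thm}\label{taut}
Let $M$ be a coupling of $G$ and $H$ in the sense of Definition \ref{coupling}. There is a unique projection valued measure $\g$ on $\widehat H$, with values in $M$, such that $\sigma_{(s,h)}(\g(C))=\g(hCs^{-1})$ for all $s\in G$, $h\in H$ and Borel $C\subseteq\widehat H$.
\end{thm}

For commutative $M$ this is the tautness property of \cite{Fur99,BFS13}, and the reduction to self-couplings is Furman's idea. We also follow the broad plan outlined in \cite{OAI26a}: count the gaps between singular values, show that positive boundary measurements are projection valued and commute, and slice two self-couplings which share a leg. No result of that preprint is used. For W*E its conclusions are stronger than ours and apply to more lattices. We do not treat other simple Lie groups.

Two arguments let us handle arbitrary coefficients. The first is a trace estimate for pairs of positions (Section \ref{sharp}), which shows that the boundary measurements are projection valued. The second is that an ergodic integrable action admits a completely positive map into its center which respects all symmetries of the action (Lemma \ref{center}). This forces the algebra attached to a Levi subgroup to be commutative.

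Section \ref{prel} fixes the terminology and proves the general lemmas. Theorem \ref{taut} is proved in Section \ref{prooftaut}, and Theorem \ref{main} in Section \ref{proofmain}.

\section{Preliminaries}\label{prel}

Groups are locally compact and second countable, von Neumann algebras have separable predual, and actions are continuous and denoted by $\sigma$. We write ucp for unital completely positive.

We use the Howe--Moore theorem \cite{HM79}: the coefficients of a unitary representation of $\SL_m(\R)$ without invariant vectors vanish at infinity. In particular, a vector fixed by a noncompact closed subgroup is fixed by $\SL_m(\R)$. For operator valued weights we refer to \cite{Tak03}.

\subsection{Couplings}\label{couplings}
Let a unimodular group $L$ act on a von Neumann algebra $\A$. For $a\in\A_+$ put $T_L(a)=\int_L\sigma_h(a)\,dh$. This is an operator valued weight from $\A$ to $\A^L$. An \emph{$L$-position} is an element $p\in\A_+$ with $T_L(p)=1$. It defines an equivariant normal ucp map
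\[
Z_p:L^\infty(L)\to\A,\qquad Z_p(F)=\int_LF(h)\sigma_h(p)\,dh.
\]

\begin{defn}\label{coupling}
A \emph{coupling} of two unimodular groups is a von Neumann algebra $M$ with a faithful normal semifinite trace $\Tr$ and commuting trace preserving actions of the two groups, each having a position of finite trace. It is \emph{ergodic} if only the scalars are fixed by both groups.
\end{defn}

Fundamental domains are positions, so vNE groups have a coupling. To get a separable predual, pass to the algebra generated by the translates of the two fundamental domains.

For $a,b\in M_+$ write $\Tr(ab)$ for $\Tr(a^{1/2}ba^{1/2})$. This expression is symmetric, is $\sigma$-weakly lower semicontinuous in each variable, and vanishes only if $ab=0$. If $L$ is one of the two groups, Fubini's theorem gives
\[
\Tr(a\,T_L(b))=\Tr(T_L(a)\,b).
\]
Take $a=c^*pc$ and $b=p'$, where $c\in M^L$ and $p,p'$ are $L$-positions. We find that $\tau_L=\Tr(p\,\cdot)$ is a faithful normal finite trace on $M^L$ which does not depend on $p$. Hence it is invariant under the other group. Also $\Tr=\tau_L\circ T_L$. In particular, if $L$ is noncompact, then $L^2(M)$ has no nonzero $L$-invariant vector.

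Couplings can be composed over a discrete group $\Lambda$, as in \cite[Proposition 5.4]{IPR19}. Let $M$ couple $L$ with $\Lambda$, with positions $q,p$. Let $M'$ couple $L'$ with $\Lambda$, with positions $q',p'$. Then $(M\ot M')^\Lambda$ couples $L$ with $L'$. Its trace is $a\mapsto(\Tr\otimes\Tr')(a(p\otimes1))$, and $T_\Lambda(q\otimes p')$ and $T_\Lambda(p\otimes q')$ are positions of finite trace.

\subsection{Observables and systems}
Let $L$ act on $\A$ and on a locally compact space $Y$. An \emph{observable} on $Y$ is a nonzero $\A$-valued positive operator valued measure $E$ with $\sigma_h(E(A))=E(hA)$. We also regard it as a completely positive map on functions. It is \emph{sharp} if it is unital and projection valued. If two unital observables satisfy $E(A)E'(A')=0$ for all disjoint compact sets $A,A'$, then they are equal and sharp. To \emph{normalize} $E$ is to pass to $E(Y)^{-1/2}E(\cdot)E(Y)^{-1/2}$ in the corner cut by the support of $E(Y)$.

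Suppose that a group $S$ acts on $\A$ commuting with $L$, and that $E$ is a unital $S$-invariant observable on a compact space $Y$. Represent $\A$ standardly on $\h$. The Stinespring space $\mathcal K=C(Y)\otimes_E\h$ carries a projection valued measure $x$, a commuting normal representation of $\A'$, and a unitary representation of $S\times L$. There is an isometry $V:\h\to\mathcal K$ with $E=V^*xV$ and with $x(C(Y))V\h$ total. Let $\widetilde\A$ be the commutant of $\A'$ on $\mathcal K$. Then $x$ is a sharp $S$-invariant observable in $\widetilde\A$, and $V$ identifies $\A$ equivariantly with a corner of $\widetilde\A$. We call this the \emph{dilation} of $E$.

\begin{lem}\label{corner}
Let $S$ act on $\W$, and let $e\in\W^S$ be a projection with central support $1$ in $\W^S$. Then there is an $S$-equivariant ucp map $e\W e\to\W$.
\end{lem}
\begin{proof}
Choose $v_i\in\W^S$ with $v_i^*v_i\leq e$ and $\sum v_iv_i^*=1$, and take $a\mapsto\sum v_iav_i^*$.
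\end{proof}

From now on $L$ is a finite, possibly empty, product of groups $\PGL_k(\R)$ with $k\geq2$, and $Y_L$ is its variety of full flags. A parabolic subgroup $Q$ maps onto the product $L_Q$ of the projective linear groups of its diagonal blocks. We denote the kernel by $R_Q$.

\begin{defn}
An \emph{$(S,L)$-system} is a von Neumann algebra $\A$ with commuting actions of $S$ and $L$, such that $\A$ has an $L$-position and $\A^L$ has an $S$-invariant faithful normal state $\varphi$.
\end{defn}

In a system, $\omega=\varphi\circ T_L$ is an $S\times L$-invariant faithful normal semifinite weight. We write $\widehat a$ for the vector of $a$ in $L^2(\A,\omega)$. A coupling of $G$ and $H$ is a $(G,H)$-system.

We recall Takesaki's imprimitivity theorem \cite[Section 10]{Tak73}. Suppose that a sharp observable on $L/Q$ takes values in the center of $\B$, where $Q$ is a closed subgroup. Then $\B$ is induced from a $Q$-algebra $\B_0$, that is, $\B=(L^\infty(L)\ot\B_0)^Q$. Automorphisms which commute with $L$ and fix the observable come from automorphisms of $\B_0$ commuting with $Q$. Observables on $L\times_QW$ lying over the given one correspond to unital observables on $W$ in $\B_0$.

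\begin{lem}\label{residue}
Let $S\times L$ act on $\A$, and suppose that $\A^L$ has an $S$-invariant faithful normal state $\varphi$. Let $Q$ be parabolic, and let $\m$ be an observable on $L/R_Q$ whose image $E$ on $L/Q$ is $S$-invariant. Then there is an $(S,L_Q)$-system $\A_Q$ with the following properties.
\begin{enumerate}
\item If $S_0\leq S$ fixes an observable on $Y_{L_Q}$ in $\A_Q$, then it fixes an observable on $Y_L$ in $\A$.
\item If $E$ is sharp, then the $L$-algebra induced from $\A_Q$ is a subalgebra of $\A$ containing the range of $\m$. Any group which acts on $\A$ commuting with $L$ and fixing $E$ acts on $\A_Q$.
\end{enumerate}
\end{lem}
\begin{proof}
Normalize $\m$ and dilate $E$. Let $\B$ be the commutant of $x$ in $\widetilde\A$, and write it as induced from $\B_0$. Put $\A_Q=\B_0^{R_Q}$. Then $\A_Q^{L_Q}=\B^L$. The map $b\mapsto V^*bV$ is faithful on $\B$, because $x(C(L/Q))V\h$ is total. Hence $\varphi(V^*\cdot V)$ is an $S$-invariant faithful normal state on $\B^L$.

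The Stinespring space of $E$ is contained in that of $\m$. Compressing to it turns $\m$ into an observable in $\B$ lying over $x$. This corresponds to a unital observable on $Q/R_Q=L_Q$ in $\B_0$, which takes values in $\A_Q$. Its value on a function in $C_c(L_Q)_+$ of integral one is a position.

For (1), induce the observable to $L\times_QY_{L_Q}=Y_L$ and compress by $V$. If $E$ is sharp, then $\widetilde\A=\A$, which gives (2).
\end{proof}

\subsection{Limits at infinity}
For $h\in\PGL_k(\R)$ with singular values $s_1\geq\dots\geq s_k$, put $\alpha_j(h)=\log(s_j/s_{j+1})$. Let $\overline{\PGL_k(\R)}$ be the closure of $\PGL_k(\R)$ in $\prod_{j<k}\mathbb P(\mathrm{End}\,\Lambda^j\R^k)$, the space of complete collineations. For general $L$, let $\overline L$ be the product of these spaces.

Left and right translations extend to $\overline L$, and the $\alpha_j$ extend to continuous functions with values in $[0,\infty]$. The set of indices with $\alpha_j=\infty$ determines a standard parabolic subgroup $Q$. This divides $\overline L$ into strata $\Xi_Q$, invariant on both sides, with $\Xi_L=L$.

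A point of $\Xi_Q$ consists of a flag in the source, a flag of type $Q$ in the target, and projective isomorphisms between their graded pieces. The target flag defines a left equivariant, right invariant map $\pi:\Xi_Q\to L/Q$. A Borel choice of orthonormal bases in the graded pieces of the source lifts $\pi$ to a left equivariant map $\Xi_Q\to L/R_Q$. We use this lift to regard observables on $\Xi_Q$ as observables on $L/R_Q$.

\begin{lem}\label{limit}
Let $\A$ be an $(S,L)$-system. Let $\Phi_j$ be normal ucp maps of $\A$ which commute with $L$ and preserve $\varphi$ on $\A^L$. Fix an ultrafilter. For a position $p$, let $\m_p=\lim_j\Phi_j\circ Z_p$ be the pointwise $\sigma$-weak limit on $C(\overline L)$. Then $\pi_*(\m_p|_{\Xi_Q})$ does not depend on $p$. In particular, it is fixed by every element of $S$ which commutes with the $\Phi_j$.
\end{lem}
\begin{proof}
The normal positive functionals $\psi$ on $\A$ with $\psi\leq\varphi$ on $\A^L$ separate points, since $\varphi$-bounded vectors are dense in any normal $\A^L$-module. Fix such a $\psi$. For $a,b$ with $T_L(a^*a)$ and $T_L(b^*b)$ bounded, define a measure on $\overline L$ by
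\[
\mu_{a,b}(F)=\lim_j\int_LF(h)\,\psi(\Phi_j\sigma_h(b^*a))\,dh,\qquad F\in C(\overline L).
\]
Its total variation is at most $\|\widehat a\|\|\widehat b\|$, and $\mu_{\sigma_ha,\sigma_hb}$ is a right translate of $\mu_{a,b}$.

Let $F$ be a right invariant bounded Borel function. Then $\mu_{a,b}(F)=\langle y\widehat a,\widehat b\rangle$ for a bounded operator $y$ which commutes with $L$. It also commutes with $\A$, because $\mu_{a,b}$ depends only on $b^*a$. Thus $y=JdJ$ with $d\in\A^L$.

The number $\langle JdJ\widehat a,\widehat a\rangle$ depends only on $d$ and $T_L(a^*a)$. Indeed, the modular group of $\omega$ restricts to that of $\varphi$, so for analytic $d$ this number is $\varphi(T_L(a^*a)\sigma^\varphi_{-i/2}(d^*))$. Taking $a=p^{1/2}$ shows that $\psi(\m_p(F))$ is independent of $p$. The last assertion follows from $\sigma_s\m_p=\m_{\sigma_s(p)}$.
\end{proof}

\subsection{Invariant observables}
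The first lemma gives two obstructions to invariance in a coupling.

\begin{lem}\label{amen}
Let $M$ be a coupling of $G$ and $H$.
\begin{enumerate}
\item If $Q\neq H$ is parabolic, then no observable on $H/Q$ is $G$-invariant.
\item A closed subgroup $S\leq G$ which fixes an observable on $Y_H$ is amenable.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Applying $\tau_G$ would give a nonzero finite $H$-invariant measure on $H/Q$.

(2) Normalize the observable, in a corner $eMe$, and dilate it to $x$ in $\widetilde M$. A $G$-position and a Borel section of $S\backslash G$ give an $S$-equivariant ucp map $L^\infty(S)\to eMe$. The projection $VV^*$ has central support $1$ in $\widetilde M^S$, as this algebra contains the range of $x$. By Lemma \ref{corner} there is an $S$-equivariant ucp map $\Psi:L^\infty(S)\to\widetilde M$.

The action of $H$ on $Y_H$ is topologically amenable \cite{ADR00}. Thus there are continuous functions $\xi_k\geq0$ on $Y_H\times H$ with $\|\xi_k(y,\cdot)\|_2=1$ and
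\[
\sup_y\|\xi_k(gy,g\,\cdot)-\xi_k(y,\cdot)\|_2\to0\qquad(g\in H).
\]
Put $\xi_{k,h}=x(\xi_k(\cdot,h))$ and
\[
\Theta_k(f)=V^*\Big(\int_H\xi_{k,h}\,\sigma_h(\Psi(f))\,\xi_{k,h}\,dh\Big)V.
\]
These maps are ucp and $S$-equivariant, and $\|\sigma_g\Theta_k-\Theta_k\|\to0$ for $g\in H$. A limit point takes values in $eM^He$. Composing it with $\tau_H/\tau_H(e)$ gives an invariant mean on $S$.
\end{proof}

\begin{lem}\label{rank}
Let $m\geq2$ and $S=\SL_m(\R)$. Let $\A$ be an $(S,L)$-system in which every factor $\PGL_k(\R)$ of $L$ has $k<m$. Then some subgroup $\SL_2(\R)\leq S$ fixes an observable on $Y_L$.
\end{lem}
\begin{proof}
We use induction on $\dim L$, for all $m$ at once. The case $L=1$ is trivial, so assume $L\neq1$, and hence $m\geq3$. Let $(a_t)$ be a nontrivial diagonal one-parameter subgroup of $S$ commuting with $S'=\SL_{m-1}(\R)$. Take a limit $\m$ as in Lemma \ref{limit} with $\Phi_j=\frac1j\int_0^j\sigma_{a_t}\,dt$. It is invariant under $(a_t)$.

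Suppose first that $\m$ charges a stratum $\Xi_Q$ where $Q$ is proper in every factor of $L$. Its image on $L/Q$ is $S'$-invariant, and all blocks of $Q$ have size less than $m-1$. Apply the induction hypothesis to the $(S',L_Q)$-system of Lemma \ref{residue}, and then part (1) of that lemma.

Otherwise we can write $L=L_1\times L_2$, where $L_1$ is a single factor and $b=\m(F\otimes1)\neq0$ for some $F\in C_c(L_1)_+$. The algebras $\A^{L_2}$ and $\A^{L_1}$ are an $(S,L_1)$-system and an $(S,L_2)$-system, respectively. Their positions are values of $Z_p$ on functions of one variable. We have $b\in\A^{L_2}$, and $d=T_{L_1}(b)$ is bounded. The vector $\widehat{b^{1/2}}\in L^2(\A^{L_2})$ is fixed by $(a_t)$, hence by $S$. So $b$ is $S$-invariant.

Cutting by the support of $d$, we may assume that $d$ is injective. By induction some $\SL_2(\R)\leq S$ fixes an observable $E_2$ on $Y_{L_2}$ in $\A^{L_1}$. For a fixed $y_1\in Y_{L_1}$, the formula
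\[
f_1\otimes f_2\mapsto\int_{L_1}f_1(hy_1)\,\sigma_h(b)^{1/2}E_2(f_2)\sigma_h(b)^{1/2}\,dh
\]
defines an $L$-equivariant, $\SL_2(\R)$-invariant completely positive map on $C(Y_L)$. It is nonzero, since otherwise $dE_2(1)=0$.
\end{proof}

\subsection{Ergodic systems}
The isometry in the next proof is the Galois map of an integrable action, see \cite{Vae01,DC11}.

\begin{lem}\label{center}
Let $m\geq2$, $S=\SL_m(\R)$ and $L=\PGL_m(\R)$. Let $\A$ be an $(S,L)$-system with $\A^L=\C$ and with no $S$-invariant observable on $Y_L$. Then $\A\cong L^\infty(L)$, where $L$ acts by left translations and $S$ acts by right translations through a nontrivial continuous homomorphism $S\to L$.
\end{lem}
\begin{proof}
Let $\h=L^2(\A,\omega)$, and let $U$ be the representation of $S\times L$ on $\h$. Since $T_L(a^*a)=\omega(a^*a)1$, the formula
\[
W(\widehat a\otimes\eta)(h)=\sigma_h(a)\eta
\]
defines an isometry $W:\h\otimes\h\to L^2(L)\otimes\h$. Write $\delta(a)$ for the operator function $h\mapsto\sigma_h(a)$, and $\lambda$ for the left regular representation of $L$. For $a\in\A$, $a'\in\A'$, $s\in S$ and $g\in L$ we have
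\begin{align*}
W(a\otimes a')&=\delta(a)(1\otimes a')W,\\
W(U_s\otimes U_s)&=(1\otimes U_s)W,\\
W(1\otimes U_g)&=(\lambda_g\otimes U_g)W.
\end{align*}

\emph{There is no $S$-invariant state on $\A$.} Such a state would give an $S$-invariant state $\psi$ on $\A'=J\A J$. For $F\in L^\infty(L)$, the operator $W^*(F\otimes1)W$ lies in $\A'\ot\A$ and is fixed by the diagonal action of $S$. The slice map $\psi\otimes\id$ is defined even if $\psi$ is singular, by first applying normal functionals to the second leg. Then $F\mapsto(\psi\otimes\id)(W^*(F\otimes1)W)$ is $L$-equivariant and $S$-invariant. Restricting it to the functions $h\mapsto f(hy)$, for a fixed $y\in Y_L$, contradicts the hypothesis.

\emph{There is an $S$-equivariant ucp map from $\A$ to its center $\mathcal Z$.} Let $\W$ be the commutant of $\delta(\A)\cup(1\otimes\A')$, with $S$ acting through $1\otimes U_s$. The algebra $\W^S$ contains $L^\infty(L)$ and $e=WW^*$. The space $L^\infty(L)W(\h\otimes\h)$ is total, so $e$ has central support $1$ in $\W^S$. The map $a\mapsto W(1\otimes a)W^*\in e\W e$ and Lemma \ref{corner} give an $S$-equivariant ucp map $\A\to\W$.

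An invariant mean on the abelian unitary group of $L^\infty(L)$ gives an $S$-equivariant conditional expectation of $\W$ onto $\W\cap L^\infty(L)'$. This algebra consists of the decomposable operators whose values commute with both $\A$ and $\A'$, so it equals $L^\infty(L)\ot\mathcal Z$. Slicing by a normal state on $L^\infty(L)$ proves the claim. It follows that $\mathcal Z$ has no $S$-invariant state.

\emph{The action of $L$ on $\mathcal Z$ is transitive.} Write $\mathcal Z=L^\infty(\Omega,\nu)$ for a compact $L$-space $\Omega$. The isometry $W$ intertwines two representations of $C(\Omega\times\Omega)$. The spectral measure class of the first is $\nu\otimes\nu$. That of the second is the image of $dh\otimes\nu$ under $(h,z)\mapsto(h^{-1}z,z)$. Hence almost every pair of points lies in one orbit, and $\mathcal Z=L^\infty(L/C)$ for a closed subgroup $C$.

Now $S$ acts on $\mathcal Z$ through a continuous homomorphism to $N_L(C)/C$. It is nontrivial, as there is no invariant state. Since the Lie algebra of $S$ is simple of dimension $\dim L$, the group $C$ is discrete and $N_L(C)$ is open. Thus $C$ centralizes the identity component of $L$, and so $C=1$. By imprimitivity, $\A$ is induced from the trivial subgroup. As $\A^L=\C$, we get $\A=L^\infty(L)$.
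\end{proof}

\section{Proof of Theorem \ref{taut}}\label{prooftaut}

Let $M$ be a coupling of $G$ and $H$, and let $p$ be an $H$-position. We begin with uniqueness, in a stronger form that is needed again in Section \ref{proofmain}. The group $\widehat H$ acts faithfully on $Y_H$. For $y\in Y_H$ let $P_y$ be its stabilizer in $G$.

\begin{lem}\label{unique}
Suppose that $\g$ is as in Theorem \ref{taut}. Then $\g_y(A)=\g(\{\gamma:\gamma y\in A\})$ is the only unital $P_y$-invariant observable on $Y_H$. The observables $\g_y$ determine $\g$ and generate its range.
\end{lem}
\begin{proof}
Let $E$ be such an observable. If $C$ is compact, then $T_H(\g(C))$ is bounded, so $\Tr(\g(C))<\infty$. Hence $C\times A\mapsto\Tr(\g(C)E(A))$ defines a Radon measure on $\widehat H\times Y_H$, invariant under $H\times P_y$. Use the coordinates $(\gamma,\gamma^{-1}y')$. Over each of the two cosets of $H$, the measure is the product of Haar measure and a finite $P_y$-invariant measure on $Y_H$. The latter is concentrated at $y$. Therefore $\g_y(A)E(A')=0$ for disjoint $A,A'$, and $E=\g_y$. The last assertion holds because the maps $\gamma\mapsto\gamma y$ separate points.
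\end{proof}

It remains to construct $\g$.

\subsection{Reduction to ergodic couplings}
Put $D=M^{G\times H}$. We claim that $\Tr$ is semifinite on $D'\cap M$. The largest central projection of $D'\cap M$ on which $\Tr$ is purely infinite is invariant, so it lies in the center of $D$. If it is nonzero, we may cut by it and assume that it equals $1$.

The element of minimal norm in the closed convex hull of $\{upu^*:u\in\mathcal U(D)\}\subseteq L^2(M)$ commutes with $D$ and has finite trace. It is therefore zero. So there are convex combinations $\Phi_j$ of the maps $\operatorname{Ad}u$ with $\|\Phi_j(p)\|_2\to0$. The resulting limit $\m_p$ vanishes on $C_c(H)$, and hence charges a stratum $\Xi_Q$ with $Q\neq H$. Since the $\Phi_j$ commute with $G$, Lemma \ref{limit} gives a $G$-invariant observable on $H/Q$. This contradicts Lemma \ref{amen}(1), and the claim follows.

The trace preserving expectation onto $D'\cap M$ maps positions to positions. Thus $D'\cap M$ is a coupling, and its fixed point algebra is central. It is a direct integral of ergodic couplings. Solutions $\g$ in the fibers are unique by Lemma \ref{unique}, so they form a measurable field and integrate to a solution in $M$.

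We may therefore assume that $M$ is ergodic and that $\Tr(p)=1$. By the Howe--Moore theorem applied to $L^2(M^H,\tau_H)$,
\begin{equation}\label{moore}
\text{an element of $M^H$ fixed by a noncompact closed subgroup of $G$ is a scalar.}
\end{equation}

\subsection{The singular flow}
Let $v_0=[e_1]\in\mathbb P^{n-1}$ and $a_t=\diag(e^{(n-1)t},e^{-t},\dots,e^{-t})$. The stabilizer of $v_0$ in $G$ is $G_0\ltimes U$, where $G_0$ is the centralizer of $(a_t)$ and $U$ is the unipotent radical. Let $S=\SL_{n-1}(\R)\leq G_0$ be the lower right block.

Consider a limit $\m$ of $\sigma_{a_{t_j}}\circ Z_p$ with $|t_j|\to\infty$. It vanishes on $C_c(H)$, because the coefficients of $G$ on $L^2(M)$ vanish at infinity. Suppose that it charges a stratum $\Xi_Q$ all of whose blocks have size less than $n-1$. Then Lemmas \ref{limit}, \ref{residue} and \ref{rank} give an $\SL_2(\R)$-invariant observable on $Y_H$, contradicting Lemma \ref{amen}(2). So $\m$ is carried by two strata: the one where only $\alpha_1$ is infinite, and the one where only $\alpha_{n-1}$ is infinite.

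Let $\mu_t$ be the probability measure $\Tr(p\,\sigma_{a_t}\sigma_h(p))\,dh$ on $H$. Put
\[
\varepsilon(N)=\sup_{t\in\R}\mu_t\big(\{h:\alpha_1(h)\geq N,\ \alpha_{n-1}(h)\geq N\}\big).
\]
Then
\begin{equation}\label{tight}
\varepsilon(N)\to0\quad\text{as }N\to\infty.
\end{equation}
Indeed, the $\mu_t$ with $t$ in a bounded interval form a norm compact set. If \eqref{tight} failed, some limit $\m$ as above would charge the closed set $\{\alpha_1=\alpha_{n-1}=\infty\}$.

Fix one limit with $t_j\to+\infty$. The masses of the two strata are invariant under $H\times S$, so they are scalars by \eqref{moore}. Twisting the action of $H$ by the inverse transpose exchanges the two strata and does not affect the statement to be proved. We may thus assume that the stratum $\Xi$ where only $\alpha_1$ is infinite has mass $z>0$.

From now on $\m$ denotes the restriction of the limit to $\Xi$, divided by $z$. Let $x=\pi_*\m$, a unital observable on $\mathbb P^{n-1}$. It is $G_0$-invariant by Lemma \ref{limit}.

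Moreover, $\m$ is $U$-invariant. To see this, let $u\in U$ and note that $u_t=a_{-t}ua_t\to1$. For $b\in M_+$ with $T_H(b)\leq1$ we have
\[
\big|\Tr\big(b\,(\sigma_{ua_t}-\sigma_{a_t})Z_p(F)\big)\big|\leq\|F\|_\infty\|\sigma_{u_t}(p)-p\|_1\to0,
\]
and such $b$ are total in $L^1(M)$. We can therefore define $x_v=\sigma_s(x)$ for $v=sv_0$.

\subsection{The observables $x_v$ are sharp}\label{sharp}
For $h\in H$ with $\alpha_1(h)>0$, let $\pi(h)\in\mathbb P^{n-1}$ be the direction of the longest axis of the image of the unit ball. This extends $\pi:\Xi\to\mathbb P^{n-1}$ continuously. Note that $H\cup\Xi$ is open in $\overline H$.

Fix a compact set $K\subseteq H\cup\Xi$ and $\delta>0$. For $N\geq1$, call a pair $(h,h')$ in $K\cap H$ \emph{$N$-admissible} if $\alpha_1(h),\alpha_1(h')\geq N$ and $d(\pi(h),\pi(h'))\geq\delta$.

\begin{lem}\label{count}
There are a constant $c$ and a compact set $\Omega\subseteq H$, independent of $N$, such that the following hold for $N$-admissible pairs.
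\begin{enumerate}
\item $\alpha_1(h^{-1}h')\geq N-c$ and $\alpha_{n-1}(h^{-1}h')\geq N-c$.
\item If $h_1^{-1}h_1'=h_2^{-1}h_2'$, then $h_2\in\Omega h_1$.
\end{enumerate}
\end{lem}
\begin{proof}
Here \emph{bounded} means lying in a compact subset of $H$ which depends only on $K$ and $\delta$. Let $d_i(b)$ be the diagonal matrix with entry $b$ in place $i$ and $1$ elsewhere. Choose a bounded $g$ with $g[e_1]=\pi(h)$ and $g[e_2]=\pi(h')$. The gaps $\alpha_2,\dots,\alpha_{n-1}$ are bounded on $K$. Also, for $b\geq1$, the map $q\mapsto d_i(b)^{-1}qd_i(b)$ keeps bounded subsets of the stabilizer of $[e_i]$ bounded. Hence
\[
h=g\,d_1(b)\,k,\qquad h'=g\,d_2(b')\,k',\qquad h^{-1}h'=k^{-1}\Delta k',\qquad\Delta=\diag(b^{-1},b',1,\dots,1),
\]
with $k,k'$ bounded and $b,b'\geq e^N$. Since $n\geq3$, this proves (1).

It also shows that $h^{-1}h'$ determines $b$ and $b'$ up to bounded factors. In (2) we may thus use the same $\Delta$ for both pairs. Then $\gamma=k_2k_1^{-1}$ and $\Delta^{-1}\gamma\Delta$ are both bounded. Normalizing $|\det\gamma|=1$, we see that the entries $b\gamma_{1j}$, $j\geq2$, are bounded. So $d_1(b)\gamma d_1(b)^{-1}$ is bounded, and so is $h_2h_1^{-1}=g_2d_1(b)\gamma d_1(b)^{-1}g_1^{-1}$.
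\end{proof}

For bounded Borel functions $F,F'\geq0$ on $H$ and $s,s'\in G$, Fubini's theorem gives
\begin{equation}\label{twopoint}
\Tr\big(\sigma_sZ_p(F)\,\sigma_{s'}Z_p(F')\big)=\int_H\Big(\int_HF(h)F'(hk)\,dh\Big)\Tr\big(p\,\sigma_{s^{-1}s'}\sigma_k(p)\big)\,dk.
\end{equation}
The outer integral is taken against a probability measure.

Let $F,F'\in C_c(\Xi)$ take values in $[0,1]$, and suppose that their supports have disjoint images under $\pi$. Extend them to $C_c(H\cup\Xi)$, and multiply the extensions by continuous cutoffs which vanish on $\{\alpha_1\leq N\}$ and equal $1$ on $\Xi$. This does not change the limits $z\m(F)$ and $z\m(F')$. For suitable $K,\delta$ and all large $N$, only $N$-admissible pairs contribute to \eqref{twopoint}.

Take $s=a_t$ and $s'=a_{t'}$. By Lemma \ref{count}, the right side of \eqref{twopoint} is at most $\operatorname{vol}(\Omega)\varepsilon(N-c)$ for all $t,t'$. Lower semicontinuity, in one variable at a time, gives
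\[
z^2\Tr(\m(F)\m(F'))\leq\operatorname{vol}(\Omega)\,\varepsilon(N-c).
\]
By \eqref{tight}, $\m(F)\m(F')=0$. Letting $F$ and $F'$ increase, we obtain $x(C)x(C')=0$ for disjoint compact sets $C,C'$. So $x$, and every $x_v$, is sharp.

If $v\neq v'$, then $x_v\neq x_{v'}$. Otherwise $x_v$ would be invariant under two distinct maximal parabolic subgroups, which generate $G$, contradicting Lemma \ref{amen}(1). The join of the range projections of the operators $x_v(f)-x_{v'}(f)$ is fixed by $H$ and by the common stabilizer of $v$ and $v'$. By \eqref{moore} it equals $1$. Thus
\begin{equation}\label{distinct}
\text{the operators $x_v(f)-x_{v'}(f)$, $f\in C(\mathbb P^{n-1})$, have total range.}
\end{equation}

\subsection{Frames}
Let $Q\leq H$ be the stabilizer of $v_0$, and let $L=L_Q=\PGL_{n-1}(\R)$. The space $\F=H/R_Q$ consists of \emph{frames} $(\xi,\phi)$, where $\xi\in\mathbb P^{n-1}$ and $\phi:\mathbb P(\R^n/v_0)\to\mathbb P(\R^n/\xi)$ is a projective isomorphism. The group $L$ acts on $\F$ on the right.

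Apply Lemma \ref{residue} to $\m$ in the algebra $M^U$. The resulting $(S,L)$-system has $L$-fixed point algebra $\C$, by \eqref{moore}. It has no $S$-invariant observable on $Y_L$, by Lemma \ref{amen}(2). By Lemma \ref{center} it is $L^\infty(L)$.

Inducing back, we obtain a sharp $U$-invariant observable $m$ on $\F$ lying over $x$. The group $G_0$ acts on it by right translations, through a homomorphism $\rho:G_0\to L$ which is nontrivial on $S$. After a right translation of $m$, we may assume that $\rho|_S$ is the standard projective representation or, for $n\geq4$, possibly its contragredient.

An equivariant unital observable on $L$ with values in $L^\infty(L)$ is right convolution by a probability measure. Hence there is a probability measure $\kappa$ on $L$ with
\begin{equation}\label{conv}
\m(F)=m\Big(\int_LF(\,\cdot\,r)\,d\kappa(r)\Big).
\end{equation}

Choose $w\in G$ with $wv_0=[e_2]$, and put $m'=\sigma_w(m)$ and $\m'=\sigma_w(\m)$. Let $\mathcal O\subseteq\F\times\F$ be the set of pairs of frames with $\xi\neq\xi'$. The group $H$ acts properly on $\mathcal O$. Indeed, $\R^n$ embeds in $\R^n/\xi\oplus\R^n/\xi'$, and these two quotients have the nonzero common quotient $\R^n/(\xi+\xi')$, which ties their scalars together.

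\begin{lem}\label{finite}
The formula $\nu(A\times A')=\Tr(m(A)m'(A'))$ defines a nonzero $H$-invariant Radon measure on $\mathcal O$. The quotient measure on $H\backslash\mathcal O$ is finite.
\end{lem}
\begin{proof}
We use functions on $\F$ which are invariant under $\PO(n-1)\leq L$. Such a function pulls back to a continuous, or compactly supported, function on $\Xi$ whenever it has that property on $\F$. Let $F,F'\geq0$ be two of them, continuous and compactly supported over disjoint subsets of $\mathbb P^{n-1}$. Apply \eqref{twopoint} with $s=a_t$ and $s'=wa_{t'}$. Lemma \ref{count}(2) and lower semicontinuity give $\Tr(\m(F)\m'(F'))<\infty$. By \eqref{conv}, $\nu$ is finite on compact rectangles in $\mathcal O$. It is therefore a Radon measure, and it is clearly invariant. It is nonzero because $x_{v_0}\neq x_{[e_2]}$.

Choose a continuous $\chi\geq0$ on $\mathcal O$ which is invariant under $\PO(n-1)^2$ and satisfies $\int_H\chi(h\,\cdot)\,dh=1$. It is an increasing limit of finite sums $\chi_0=\sum_iF_i\otimes F_i'$ of products as above. Fix such a sum and extend the $F_i,F_i'$ to $C_c(H\cup\Xi)_+$. Using cutoffs at level $N$ as before, \eqref{twopoint} and Lemma \ref{count}(2) give
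\[
z^2\sum_i\Tr(\m(F_i)\m'(F'_i))\leq\sup_{(h,h')}\int_\Omega\chi_0(gh,gh')\,dg,
\]
where the supremum is over $N$-admissible pairs. As $N\to\infty$, these pairs accumulate only at pairs in $\Xi\times\Xi$ with distinct images under $\pi$. There the integral is at most $1$. By continuity, the left side is at most $1$.

Now \eqref{conv} and monotone convergence give
\[
\int_L\int_L\int_{\mathcal O}\chi(fr,f'r')\,d\nu(f,f')\,d\kappa(r)\,d\kappa(r')\leq z^{-2}.
\]
For every $r,r'$, the inner integral is the total mass of the quotient measure.
\end{proof}

For a pair of frames in $\mathcal O$, the line $\xi\vee\xi'$ is a point of $\mathbb P(\R^n/\xi)$. Its preimage under $\phi$ defines an $H$-invariant map $\mathcal O\to\mathbb P(\R^n/v_0)$. Push the quotient measure forward to a nonzero finite measure $\bar\nu$.

The group $S_1=\{s\in S:se_2=e_2\}\cong\SL_{n-2}(\R)\ltimes\R^{n-2}$ fixes both $v_0$ and $[e_2]$. It acts on $m$ and $m'$ by right translations and preserves $\Tr$. Hence $\bar\nu$ is $\rho(S_1)$-invariant.

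A finite measure invariant under a one-parameter group of transvections is concentrated on its fixed points. In the contragredient case, $\bar\nu$ would thus live on a projective space $\mathbb P^{n-3}$ and be $\SL_{n-2}(\R)$-invariant, which is impossible for $n\geq4$. So $\rho|_S$ is standard, and $\bar\nu$ is concentrated at the point given by the line $v_0\vee[e_2]$. Since $\rho(S)$ has trivial centralizer in $L$, the homomorphism $\rho$ is the standard one on all of $G_0$.

Translating by $G$, we now have for every $v\in\mathbb P^{n-1}$ a sharp observable $m_v$ on the space of pairs $(\xi,\phi)$, where $\phi:\mathbb P(\R^n/v)\to\mathbb P(\R^n/\xi)$ is a projective isomorphism. It lies over $x_v$. For a line $\ell\ni v$, let $y_{v,\ell}$ be its image under $(\xi,\phi)\mapsto\phi(\ell)$, a sharp observable on the space of lines.

We have shown that $\phi(\ell)=\xi\vee\xi'$ almost everywhere on $\mathcal O$, where $\ell$ joins the two source points. The same holds with the two points exchanged. Consequently, for distinct $v,v'\in\ell$,
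\begin{equation}\label{adjacent}
x_v(C)\,y_{v,\ell}(A)\,y_{v',\ell}(A')\,x_{v'}(C')=0\quad\text{whenever }C\cap C'=\emptyset\text{ and }A\cap A'=\emptyset.
\end{equation}

\subsection{Commutation}
\begin{lem}\label{lines}
The observable $y_{v,\ell}$ does not depend on $v\in\ell$.
\end{lem}
\begin{proof}
Take three distinct points of $\ell$, and write $(x_i,y_i)$, $i=1,2,3$, for the corresponding observables. For each $i$, the observables $x_i$ and $y_i$ commute. Also $x_i(C)y_i(A)=0$ if no line of $A$ meets $C$. By \eqref{adjacent}, for $i\neq j$:
\begin{itemize}
\item if $A\cap A'=\emptyset$, then $y_i(A)y_j(A')$ intertwines $x_i$ and $x_j$;
\item if $C\cap C'=\emptyset$, then $x_i(C)x_j(C')$ intertwines $y_i$ and $y_j$.
\end{itemize}
For disjoint $A,A'$ and disjoint $C,C'$, put
\[
X=y_1(A)y_2(A')x_2(C)x_3(C')=x_1(C)y_1(A)\,y_2(A')\,y_3(A')x_3(C').
\]
The two expressions show that $X=0$ if no line of $A$ meets $C$, or no line of $A'$ meets $C$, or no line of $A'$ meets $C'$.

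Suppose instead that no line of $A$ meets $C'$. Let $B$ be the complement of $A'$. By \eqref{adjacent} for the first and third points,
\[
-X=x_1(C)y_1(A)\,y_2(B)\,y_3(A')x_3(C')=x_1(C)y_1(A)\,y_2(B)x_2(C')\,y_3(A').
\]
Here $y_2(A)x_2(C')=0$ by assumption, and $x_1(C)y_1(A)y_2(B\setminus A)x_2(C')=0$ by \eqref{adjacent}. So $X=0$ in this case too.

Two distinct lines cannot both contain two distinct points. If the four sets are compact, we can therefore partition them into finitely many pieces so that one of the four cases applies to each quadruple of pieces. Hence $X=0$ for compact sets, and by regularity for Borel sets. Since
\[
x_2(C)-x_3(C)=x_2(C)x_3(C^c)-x_2(C^c)x_3(C),
\]
the operator $y_1(A)y_2(A')$ annihilates the range of every $x_2(f)-x_3(f)$. By \eqref{distinct} it is zero. So $y_1=y_2$.
\end{proof}

Write $y_\ell$ for this observable. If two lines $\ell\neq\ell'$ meet at $v$, then $y_\ell$ and $y_{\ell'}$ are both images of $m_v$. So they commute, and $x_v$ is their point of intersection. Any two points $v,v'$ are vertices of a triangle, and the observables of its three sides commute pairwise. Hence $x_v$ and $x_{v'}$ commute.

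We may now regard the $x_v$ as random points, that is, measurable functions on one standard measure space. By \eqref{distinct}, $x_v\neq x_{v'}$ almost surely for $v\neq v'$. Thus $y_{v\vee v'}=x_v\vee x_{v'}$. The observable $m_v$ is determined by the $y_\ell$ with $\ell\ni v$, so it is given by a random projective isomorphism $\phi_v$. For each $v'\neq v$ we have $\phi_v(v\vee v')=x_v\vee x_{v'}$ almost surely.

Fix $n+1$ points $v_0,\dots,v_n$ in general position. As the $\phi_{v_i}$ are projective isomorphisms, the points $x_{v_0},\dots,x_{v_n}$ are in general position as well. Let $g$ be the unique random element of $H$ with $gv_i=x_{v_i}$ for all $i$. The map $\phi_{v_i}$ agrees with $g$ on the $n$ lines $v_i\vee v_j$, so it is induced by $g$.

Any other point $v$ is the intersection of two distinct lines $v_i\vee v$ and $v_j\vee v$. Hence $x_v=gv$ almost surely, for every $v$. Let $\g$ be the spectral measure of $g$. The relations $\sigma_s(x_v)=x_{sv}$ and $\sigma_h(x_v(C))=x_v(hC)$ give the required equivariance. This proves Theorem \ref{taut}.

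\section{Proof of Theorem \ref{main}}\label{proofmain}

Suppose that $\Lambda$ is vNE to $\Gamma$. The image $\Delta$ of $\Gamma$ in $H$ is a lattice, and $\Gamma\to\Delta$ has finite kernel. Composing the given coupling over $\Gamma$ with $L^\infty(G)$ gives a coupling $M_G$ of $G$ and $\Lambda$. Composing it with $L^\infty(H)$ gives a coupling $M_H$ of $H$ and $\Lambda$. Theorem \ref{taut} provides a projection valued measure $\g$ on $\widehat H$ in $(M_G\ot M_H)^\Lambda$.

Let $\g_{12}$ and $\g_{13}$ be the two copies of $\g$ in $M_G\ot M_H\ot M_H$, on the indicated legs. The proof of the next lemma averages a boundary map over an abelian algebra, in the spirit of \cite{BC15}.

\begin{lem}\label{legs}
The measures $\g_{12}$ and $\g_{13}$ commute.
\end{lem}
\begin{proof}
Integrating an $H$-position over a fundamental domain of $\Delta$ gives a $\Delta$-position of finite trace. So $M_H^\Delta$ has a $\Lambda$-invariant faithful normal finite trace. It follows that
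\[
N=(M_G\ot M_H\ot M_H^\Delta)^\Lambda
\]
is a coupling of $G$, acting on the first leg, and $H$, acting on the second. Its measure from Theorem \ref{taut} is $\g_{12}$.

Let $\mathcal C\subseteq N$ be the abelian von Neumann algebra generated by the projections $\g_{13}(C)$ with $\Delta C=C$. It is fixed pointwise by $H$ and globally by $G$.

Fix $y\in Y_H$. The unital observables on $Y_H$ in $N$ form a nonempty compact convex set, on which $\mathcal U(\mathcal C)\rtimes P_y$ acts by continuous affine maps. This group is solvable, so it has a fixed point. The fixed observable is $P_y$-invariant and commutes with $\mathcal C$. By Lemma \ref{unique} it equals $(\g_{12})_y$. As $y$ was arbitrary, $\g_{12}$ commutes with $\mathcal C$.

Now let $H$ act on the third leg, which fixes $\g_{12}$. We see that $\g_{12}$ commutes with $\g_{13}(C)$ whenever $C$ is invariant under some conjugate of $\Delta$. The conjugates of $\Delta$ have trivial intersection, and countably many of them suffice. Hence these sets $C$ generate the Borel sets of $\widehat H$.
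\end{proof}

Let $B\subseteq M_G$ be the von Neumann algebra generated by the slices $(\id\otimes\psi)(\g(F))$, where $\psi$ is a normal state on $M_H$ and $F\in C_c(\widehat H)_+$. Slicing the second and third legs in Lemma \ref{legs} shows that $B$ is abelian. It is invariant under $G\times\Lambda$, by the equivariance and $\Lambda$-invariance of $\g$.

For each such slice $b$, the element $T_G(b)$ is bounded, so $b$ has finite trace. The slices increase to $1$ as $F$ does. Therefore $\Tr$ is semifinite on $B$. The trace preserving expectation onto $B$ is equivariant, so $B$ contains a $G$-position and a $\Lambda$-position of finite trace. Integrating the former over a fundamental domain of $\Gamma$ in $G$ gives a $\Gamma$-position of finite trace.

Write $B=L^\infty(X,\mu)$, where $\Gamma\times\Lambda$ acts on $(X,\mu)$ preserving the measure. After taking the product with a Bernoulli shift of $\Gamma\times\Lambda$, we may assume that this action is free. Each of the two groups has a nonnegative integrable function whose sum over almost every orbit is $1$. In each orbit choose a point where this function is largest, breaking ties by a Borel linear order. This gives a fundamental domain, whose measure is the integral of the function. Both fundamental domains thus have finite measure, and $\Lambda$ is measure equivalent to $\Gamma$. \qed

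\end{document}
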